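\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\hh}{\mathsf h}
\newcommand{\cc}{\mathfrak c}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}
\title[Finite predictability near a power-law shear flow]
{Finite Predictability of $2$D Euler Evolutions\\ near a Power-Law Shear Flow}
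\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Lorenz's law of error growth for a shear layer in the unforced
two-dimensional Euler equations. Fix $1/2<\alpha<1$, smooth the profile
$\sgn(y)|y|^\alpha$ at scale $\eps$, and add a localized perturbation of the
same width. Its shape may be any divergence-free test field outside one
hyperplane, and its amplitude may be as small as any power of $\eps$. After a
delay that vanishes with $\eps$, the $L^2$ norm of the error is comparable to
$t^{(1+\alpha)/(1-\alpha)}$ at every time of a fixed interval, and the error
is concentrated within distance $Ct^{1/(1-\alpha)}$ of its source. The
constants in these bounds do not depend on $\eps$ or on the shape of the
perturbation. In the limit $\eps\to0$, the explicit shear flow, whose
vorticity is positive and lies in $L^p$ for all $p<1/(1-\alpha)$, has a
continuum of Lagrangian evolutions, and no limit of the perturbed flows is the
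stationary one. No hierarchy of vortices is placed in the datum and no phase
is tuned. The proof combines a virial identity for the adjoint Rayleigh mode
with a concentration theorem and a nonlinear coercivity estimate for Arnold's
invariant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

This paper concerns the Euler equations in the channel
$\D=(\R/2\pi\mathbb Z)\times(-1,1)$,
\begin{equation}\label{eq:euler}
 \partial_tu+u\cdot\nabla u+\nabla P=0,\qquad \operatorname{div}u=0,\qquad
 u_2|_{\partial\D}=0.
\end{equation}
Points are written $z=(x,y)$. We take
$\omega=\curl u=\partial_yu_1-\partial_xu_2$, so that an increasing shear
profile has positive vorticity.

Bounded vorticity determines a unique evolution \cite{Yudovich}. Vorticity in
$L^p$, $p<\infty$, does not, by recent theorems of Hou, Qin, Song and Zhang
\cite{HQSZ,HQSZ2}, Choi \cite{Choi} and Coiculescu \cite{Coiculescu}. In those
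works a perturbation climbs from arbitrarily small scales to a fixed scale in
finite time. It climbs along an infinite hierarchy of unstable vortices,
placed in the datum for that purpose.

One would like to know whether a fluid generates such a cascade unaided, from
a simple flow and a typical perturbation. Lorenz \cite{Lorenz} predicted that
it does. If velocity differences at distance $r$ have size $r^\alpha$ with
$\alpha<1$, then an error at scale $r$ should reach scale $2r$ in a time of
order $r^{1-\alpha}$. These times are summable. At time $t$ the error should
therefore have reached the scale
\begin{equation}\label{eq:r}
 r(t)=t^{1/(1-\alpha)},
\end{equation}
however small it was at first. An error that starts at one point should have
amplitude $r(t)^\alpha$ on a region of diameter $r(t)$, and so $L^2$ norm
$r(t)^{1+\alpha}$. This finite horizon of predictability is called the
\emph{real butterfly effect} in \cite{PDS}. We prove it, with matching upper
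and lower bounds, for the simplest flow having Lorenz's scaling.

\subsection{Statement of the results}

Fix $1/2<\alpha<1$ and put
\[
 U_\eps(y)=y\,(\eps^2+y^2)^{(\alpha-1)/2},\qquad U_0(y)=\sgn(y)|y|^\alpha .
\]
Each $U_\eps(y)e_1$ is a stationary solution of \eqref{eq:euler}. A
\emph{seed} is a divergence-free field $V\in C_c^\infty(\R^2;\R^2)$ such that
\begin{equation}\label{eq:seed}
 \int_{\R^2}U_1(y)\,V(z)\cdot e_1\dd z\ne0 .
\end{equation}
For $a>0$ and small $\eps>0$, let $u^{\eps,a}$ be the global smooth solution
of \eqref{eq:euler} with
\begin{equation}\label{eq:data}
 u^{\eps,a}(0,z)=U_\eps(y)e_1+a\,\eps^\alpha V(z/\eps).
\end{equation}

\begin{theorem}[The law of error growth]\label{thm:main}
Let $1/2<\alpha<1$ and $n\ge1$. There are $c,C,t_0>0$, depending only on
$\alpha$ and $n$, with the following property. For every seed $V$ there are
$a_0\in(0,1]$ and $C_V>0$ such that, whenever
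\begin{equation}\label{eq:range}
 0<a\le a_0,\qquad C_V\,\eps^{1-\alpha}a^{-1/n}\le t\le t_0,
\end{equation}
the error $v=u^{\eps,a}-U_\eps e_1$ satisfies
\begin{gather}
 c\,r(t)^{1+\alpha}\le\|v(t)\|_{L^2}\le C\,r(t)^{1+\alpha},\qquad
 \|v(t)\|_{L^\infty}\le C\,r(t)^{\alpha},\label{eq:law}\\
 \int_0^t\!\!\int_{|z|>Cr(t)}|v|^2\le\frac1{100}\int_0^t\!\!\int_\D|v|^2 .
 \label{eq:local}
\end{gather}
\end{theorem}

For example, take $a=\eps^m$ and $n>m/(1-\alpha)$. The two smooth data agree
outside a disk of radius $O(\eps)$ and differ by $O(\eps^{m-k})$ in $C^k$. The
lower endpoint in \eqref{eq:range} tends to zero with $\eps$. Thus improving
the initial accuracy improves the forecast at a fixed time $t\le t_0$ by at
most a constant factor.

\begin{definition}
A \emph{Lagrangian evolution with $L^p$ vorticity}, $p>2$, is a weak solution
of \eqref{eq:euler} with $\omega\in C_tL^p$ and
$\omega(t)\circ X(t)=\omega(0)$, where $X$ is the measure-preserving regular
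Lagrangian flow of $u$.
\end{definition}

\begin{theorem}[Nonuniqueness of the power-law shear flow]\label{thm:limit}
Let $n,V,a_0,t_0$ be as in Theorem~\ref{thm:main}, and let $a_j\le a_0$ and
$\eps_j^{1-\alpha}a_j^{-1/n}\to0$. The sequence $u^{\eps_j,a_j}$ is precompact
in $C([0,t_0]\times\overline\D)$. Every limit point $u$ is an
energy-conserving Lagrangian evolution from $U_0e_1$, with $L^p$ vorticity for
all $2<p<1/(1-\alpha)$. The difference $v=u-U_0e_1$ satisfies \eqref{eq:law}
and \eqref{eq:local} for all $0<t\le t_0$. The horizontal translates of $u$
are pairwise distinct evolutions from $U_0e_1$.
\end{theorem}

Every finite $p$ is covered by taking $\alpha$ close to one. If the seed is
placed at a uniformly distributed point of the line $y=0$, then every limiting
law is a probability measure without atoms on the evolutions of one
deterministic datum. This is spontaneous stochasticity in the sense of
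\cite{TBM,BMEG}. We do not prove that the limit point is unique or
self-similar. Viscosity and the range $\alpha\le1/2$ are not treated.

\subsection{Dynamical generation of the error}\label{subsec:mechanism}

The perturbation soon leaves the linear regime, and we do not describe the
resulting motion. We show instead that no Euler solution of this kind can grow
slowly. Choose units in which the current time is one, and suppose that the
error is still small.

\paragraph{\textbf{A small error is a point source.}}
The shear velocity vanishes on the singular line, so fluid near the line
hardly moves. The layer remains regular away from the seed, and almost all of
the error energy stays near the origin.

\paragraph{\textbf{The source has a sign.}}
The layer has unstable waves of length comparable to one. The error forces
them through its Reynolds stress, which has no sign. After a correction by
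Casimir densities, however, the forcing by a point source is a positive
multiple of $\|v_2\|_{L^2}^2$. The small-scale motion cannot cancel its own
effect on the long wave.

\paragraph{\textbf{Slow growth is contradictory.}}
Arnold's invariant shows that $\|v_2\|_{L^2}$ controls the whole error. The
long wave thus receives an input comparable to the error energy and amplifies
it exponentially. Polynomial growth of a small error is therefore impossible.
The argument applies at every scale, and it keeps the error above a fixed
fraction of the size predicted by \eqref{eq:r}.

\subsection{Literature review}

\paragraph{\textbf{Nonuniqueness with $L^p$ vorticity.}}
Vishik \cite{Vishik,ABC} proved nonuniqueness with a force. The unforced
results closest to ours use arrays of four-vortex configurations
\cite{HQSZ,Choi}, arrays of neutral radial vortices \cite{HQSZ2}, or nested
annuli \cite{Coiculescu}, all in the plane. The data in
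\cite{HQSZ2,Choi,Coiculescu} belong to every finite $L^p$, which ours does
not. From these works we take the idea of producing the second evolution as
the limit of a perturbation at a vanishing scale. In each of them the datum
and the perturbation are constructed together. Here the datum is an explicit
homogeneous flow, the conclusion holds for every seed, and the separation rate
is determined. Convex integration gives nonuniqueness for the flat vortex
sheet \cite{Sz} and for truncated power-law vortices \cite{Mengual}, without
$L^p$ control of the vorticity at positive times.

\paragraph{\textbf{Homogeneous data.}}
Bressan and Shen \cite{BS} found numerical evidence of nonuniqueness for
homogeneous vorticities. Self-similar solutions from large homogeneous data
are constructed in \cite{ChoiSS,HQSZ3}. The radial power-law vortex was
proposed as a candidate in \cite{ABC}, but Binz and Coiculescu \cite{BC} have
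proved uniqueness for it in a natural class of renormalized solutions.
Theorem~\ref{thm:limit} shows that the power-law shear behaves in the opposite
way.

\paragraph{\textbf{Predictability and instability.}}
Lorenz's prediction was developed through closure models \cite{Lorenz,LK} and
is supported by simulations of shear layers and shell models \cite{TBM,BMEG}.
Self-similar growth from a localized disturbance of a shear layer was computed
in \cite{HBZ}. The rigorous theory of nonlinear instability \cite{Grenier,Lin}
follows one growing mode until it saturates, and does not follow the transfer
to larger scales. We know of no earlier proof of a law such as \eqref{eq:law}
for the Euler equations.

\subsection{Analytical ingredients and organization of the proof}

Section~\ref{sec:layer} treats the isolated layer. It uses Arnold's
energy--Casimir invariant \cite{Arnold} in the local form of McIntyre and
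Shepherd \cite{MS}. Section~\ref{sec:three} rescales the problem and states
three estimates. Section~\ref{sec:conc} deduces concentration and the upper
bound. Section~\ref{sec:growth} proves the virial identity, which is related
to the moment identities used in \cite{ISG}, and excludes slow growth.
Section~\ref{sec:completion} proves the theorems. The three estimates are
proved in Section~\ref{sec:proofs}. The second of them uses distance weights
in the manner of Nagumo \cite{Nagumo}. The third starts from the
one-dimensional completion of squares of Modica and Mortola \cite{MM}.

\subsection*{Conventions}
We write $\|\cdot\|$ for the spatial $L^2$ norm, $B_\rho$ for the disk of
radius $\rho$ about the origin, and $|x|$ for the periodic distance to zero.
Constants depend only on $\alpha$ unless stated otherwise. We fix
\[
 \mu=\frac1{1-\alpha},\qquad N=\frac{3+\alpha}{1-\alpha},\qquad 2<q<\mu .
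\]
The norm of $L^q_{\rm ul}$ is the supremum of the $L^q$ norms over unit disks.

\section{The isolated shear layer}\label{sec:layer}

We work in $\D_R=(\R/2\pi R\mathbb Z)\times(-R,R)$ with $R\ge10$ and
$0<\eps\le1$. Put $U=U_\eps$, $\Omega=U'$ and $\Psi(y)=\int_0^yU$. The
function $\Omega=(\eps^2+\alpha y^2)(\eps^2+y^2)^{(\alpha-3)/2}$ is even and
strictly decreasing on $[0,\infty)$, and
\begin{equation}\label{eq:profile}
 |U|\le|y|^\alpha,\quad \Omega\asymp(\eps+|y|)^{\alpha-1},\quad
 |\Omega'|\le\frac{C|U|}{\eps^2+y^2},\quad \tfrac12|yU|\le\Psi\le|yU| .
\end{equation}
Since $\alpha>1/2$, the norm $\|\Omega\|_{L^q(-1,1)}$ is bounded uniformly in
$\eps$.

\subsection{The local invariants}

Let $u=Ue_1+v$ be a smooth Euler solution in $\D_R$ with $\omega>0$, and put
$\varpi=\curl v=\omega-\Omega$. Then
\begin{equation}\label{eq:v}
 \partial_tv+U\partial_xv+\Omega v_2e_1+\nabla P=-v\cdot\nabla v,\qquad
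 \frac{\mathrm d}{\mathrm dt}\|v\|^2=-2\int\Omega v_1v_2 .
\end{equation}
Let $\eta(t,z)$ be the initial height of the particle located at $z$, and let
$\ell=y-\eta$. Thus $(\partial_t+u\cdot\nabla)\ell=v_2$ and $\ell(0)=0$.

Let $\mathsf y:(0,\infty)\to[0,\infty)$ be the inverse of
$\Omega|_{[0,\infty)}$, extended by zero beyond $\Omega(0)$. For a smooth even
function $\beta$, define
\[
 A_\beta=\int_{\Omega(y)}^{\omega}\bigl(\beta(y)-\beta(\mathsf y(s))\bigr)\dd s,
 \qquad A=A_\Psi\ge0 .
\]

\begin{lemma}\label{lem:invariants}
One has
\begin{equation}\label{eq:Abeta}
 (\partial_t+u\cdot\nabla)A_\beta
 =\beta'(y)\bigl(\partial_y(v_1v_2)+\tfrac12\partial_x(v_1^2-v_2^2)\bigr).
\end{equation}
The quantity $\int A-\frac12\|v\|^2$ is constant in time. Wherever
$\omega=\Omega(\eta)$,
\begin{equation}\label{eq:Apoint}
 A+|U(y)-U(\eta)|^2\le C\ell^2|\eta|^{2\alpha-2}.
\end{equation}
\end{lemma}

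\begin{proof}
At fixed $\omega$, the $y$-derivative of $A_\beta$ is $\beta'\varpi$. Since
$\omega$ is transported, the left side of \eqref{eq:Abeta} equals
$\beta'v_2\varpi$, and $\operatorname{div}v=0$ gives the stated form. Take
$\beta=\Psi$, integrate, and compare with \eqref{eq:v} to get the conservation
law.

If $\omega=\Omega(\eta)$, then
$A=\int_{|y|}^{|\eta|}(\Psi(s)-\Psi(y))|\Omega'(s)|\dd s$. By
\eqref{eq:profile}, this is at most $C|\eta|^{2\alpha}$ for
$|y|\le|\eta|/2$, at most $C|y|^{1+\alpha}|\eta|^{\alpha-1}$ for
$|y|\ge2|\eta|$, and at most $C\ell^2|\eta|^{2\alpha-2}$ in between. Each case
gives the bound for $A$. The bound for $U$ follows from
\begin{equation}\label{eq:Udiff}
 |U(y)-U(y')|\le C|y-y'|\,(\eps+|y|+|y'|)^{\alpha-1}.\qedhere
\end{equation}
\end{proof}

\subsection{The adjoint Rayleigh mode}

The adjoint of the linear part of \eqref{eq:v}, on divergence-free fields
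tangent to the walls, is
\begin{equation}\label{eq:adjoint}
 \partial_t\xi+U\partial_x\xi-\Omega\xi_1e_2+\nabla\widetilde P=0,
 \quad\text{with curl}\quad
 (\partial_t+U\partial_x)\curl\xi=-2\Omega\,\partial_x\xi_1 .
\end{equation}
The two forms are equivalent for fields with zero horizontal mean. Every
solution satisfies
\begin{equation}\label{eq:duality}
 \frac{\mathrm d}{\mathrm dt}\int v\cdot\xi=\int v\otimes v:\nabla\xi .
\end{equation}
For $k\in R^{-1}\mathbb Z\setminus\{0\}$, the field
$\xi=(\varphi_y,-\varphi_x)$ with
$\varphi=\Re(e^{\ii kx-k\gamma t}\zeta(y))$ solves \eqref{eq:adjoint} if
\begin{equation}\label{eq:rayleigh}
 \zeta''+\frac{2\Omega}{U+\ii\gamma}\zeta'=k^2\zeta,\qquad\zeta(\pm R)=0 .
\end{equation}

\begin{proposition}\label{prop:mode}
There are $0<\gamma_-<\gamma_+$ such that, for all sufficiently small $\eps$
and $1/R$ and all $k\in[1,2]$, problem \eqref{eq:rayleigh} has a solution with
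$\gamma\in[\gamma_-,\gamma_+]$, $\zeta(0)\in\R$, $\zeta'(0)=\ii$ and
$|\zeta|+|\zeta'|\le Ce^{-|y|/2}$. For $|y|\le1$,
\begin{equation}\label{eq:expansion}
 \zeta'=\ii-\frac{2U}\gamma+O(|y|),\qquad
 \zeta''+k^2\zeta=2k^2\zeta(0)-\frac{2\Omega}\gamma+O(|y|^{2\alpha-1}).
\end{equation}
\end{proposition}

\begin{proof}
For $\gamma>0$, solve the equation on $[0,R]$ with $\zeta(R)=0$,
$\zeta'(R)>0$ and $|\zeta(1)|+|\zeta'(1)|=1$. The function
$f=(U+\ii\gamma)\zeta$ satisfies $f''=(k^2+\Omega'/(U+\ii\gamma))f$. By
\eqref{eq:profile}, $(|f|^2)''\ge|f|^2$ beyond a fixed $y_0\ge1$. The maximum
principle and the monotonicity of $|U+\ii\gamma|$ give
$|\zeta(y)|\le|\zeta(y_0)|e^{-(y-y_0)/2}$ for $y\ge y_0$. The coefficients of
\eqref{eq:rayleigh} are bounded on $[1,R]$, so
$|\zeta|+|\zeta'|\le Ce^{-y/2}$ there, uniformly in $\gamma$. On $[0,1]$ the
coefficient of $\zeta'$ has $L^1$ norm at most $2/\gamma$. Hence
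$|\zeta|+|\zeta'|\asymp1$ on $[0,1]$ when $\gamma$ is bounded below.

Put $W=(U+\ii\gamma)^2$ and $\varrho=W\zeta'$, so that $\varrho'=k^2W\zeta$.
Integration by parts gives
\begin{equation}\label{eq:modeenergy}
 \gamma^2\zeta'(0)\overline{\zeta(0)}
 =\int_0^RW\bigl(|\zeta'|^2+k^2|\zeta|^2\bigr)\dd y .
\end{equation}
For $\gamma\ge1$ the real part is at most $C-c\gamma^2$. It is therefore
negative at some fixed $\gamma_+>1$.

We claim that it is positive at some fixed $\gamma_-<1$, for all small $\eps$
and $1/R$. Otherwise there is a sequence with $\gamma\to0$, $R\to\infty$ and
$\eps\to0$ as fast as we please, along which it is nonpositive. Since $|W|$
increases, $|W\zeta|(y)\le C+\int_y^1|\varrho|$ on $[0,1]$. Gr\"onwall's
inequality then gives $|\varrho|+|\varrho'|\le C$ there. As $y^{1-2\alpha}$ is
integrable at zero and $y^{-2\alpha}$ at infinity,
\[
 \zeta(0)=\zeta(1)-\int_0^1\frac\varrho W
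 =-\varrho(0)\int_0^\infty\frac{\mathrm dy}{(y^\alpha+\ii\gamma)^2}+O(1)
 =-C_\alpha\varrho(0)(\ii\gamma)^{1/\alpha-2}+O(1),
\]
with $C_\alpha>0$. Moreover $|\varrho(0)|$ is bounded below. If it were not, a
subsequence would converge to a nonzero, exponentially decaying solution of
$(y^{2\alpha}\zeta')'=k^2y^{2\alpha}\zeta$ on $(0,\infty)$ with
$y^{2\alpha}\zeta'=O(y)$. Such a solution is bounded, and integration by parts
shows that it vanishes. Since $\varrho(0)=-\gamma^2\zeta'(0)$, we obtain
\[
 \gamma^{-2}\Re\frac{\zeta(0)}{\zeta'(0)}
 =C_\alpha\gamma^{1/\alpha-2}\cos\Bigl(\frac\pi2\Bigl(2-\frac1\alpha\Bigr)\Bigr)
 +O(1)\longrightarrow+\infty .
\]
This contradiction proves the claim.

By continuity, the real part of \eqref{eq:modeenergy} vanishes at some
$\gamma\in[\gamma_-,\gamma_+]$. Its imaginary part is bounded below, and hence
so is $|\zeta'(0)|$. Multiply $\zeta$ by $\ii/\zeta'(0)$, which makes
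$\zeta(0)$ real, and extend by $\zeta(-y)=\overline{\zeta(y)}$. Finally,
$\varrho=-\ii\gamma^2+O(|y|)$ and $U^2\le|y|$ give the first expansion in
\eqref{eq:expansion}. The second follows from \eqref{eq:rayleigh}.
\end{proof}

\section{The rescaled problem and three technical estimates}\label{sec:three}

\subsection{Admissible solutions and scaling}

With $v^0=v(0)$, define the initial moment and the accumulated error by
\[
 I=-\int Uv^0_1,\qquad M(T)=\int_0^T\bigl(|I|+\|v(t)\|^2\bigr)\dd t .
\]

\begin{definition}\label{def:admissible}
Let $0<\sigma\le1/10$. A smooth solution is \emph{$\sigma$-admissible} if
$R\ge1/\sigma$, $\eps\le\sigma$, $\supp v^0\subset B_\sigma$,
$|\curl v^0|\le\Omega/2$, $0<|I|\le\sigma$, and
\[
 \|v^0\|^2+\int A(0)+\int|z||v^0|\le\sigma|I| .
\]
\end{definition}

For such a solution, $\frac12\Omega(\eta)\le\omega\le\frac32\Omega(\eta)$
everywhere, and $\omega=\Omega(\eta)$ on particles that start outside
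$B_\sigma$. By Lemma~\ref{lem:invariants} and measure preservation,
\begin{equation}\label{eq:basic}
 \Bigl|\int A-\tfrac12\|v\|^2\Bigr|\le\sigma|I|,\qquad
 \|\ell(t)\|^2\le tM(t),\qquad \|\ell(t)\|_\infty\le\int_0^t\|v\|_\infty .
\end{equation}

To \emph{rescale at time $\tau$} is to replace $u$ by
$\tau^{-\alpha\mu}u(\tau t,\tau^\mu z)$. This multiplies $R$ and $\eps$ by
$\tau^{-\mu}$. It multiplies $I$, $\|v\|^2$ and $\int A$ by $\tau^{1-N}$, and
$\int|z||v^0|$ by $\tau^{-N}$. It replaces $M(T)$ by $\tau^{-N}M(\tau T)$. For
$\tau\ge1$ it preserves every condition of Definition~\ref{def:admissible}
except the lower bound on $R$.

\subsection{The three technical inputs}

Extend $v_1$ evenly and $v_2$ oddly across the walls, and define
$H^{\pm1}$ on the resulting torus. Let $\Pi_K$ be the projection onto
horizontal frequencies of size at most $K$, and put
\[
 \nu(T)=\sup_{t\le T}\bigl(\|v(t)\|_\infty+\|\nabla v(t)\|_{L^q_{\rm ul}}\bigr).
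\]

\begin{lemma}[Weak and uniform bounds]\label{lem:weak}
\textup{(a)} For $K\ge1$,
\[
 \|\Pi_Kv(t)\|_{H^{-1}}\le Ce^{CKt}
 \Bigl(\|v^0\|+\int_0^t\|v\|_\infty\|v\|\Bigr).
\]
\textup{(b)} For every $\nu_0>0$ there is $\sigma>0$ such that
$\nu(T)\le\nu_0$ whenever the solution is $\sigma$-admissible, $T\le1$ and
$M(T)\le\sigma$.
\end{lemma}

\begin{lemma}[The layer away from the seed]\label{lem:quiet}
For $0<\rho\le1$ there are $\nu_\rho,\kappa_\rho,C_\rho>0$ with the following
property. If $T\le1$, $\supp v^0\subset B_{\rho/4}$ and $\nu(T)\le\nu_\rho$,
then for $0<\kappa\le\kappa_\rho$,
\[
 \int_0^T\!\!\int_{|x|\ge\rho,\ |\eta|\le\kappa}
 \bigl(|v|^2+A+\Omega(y)^2v_2^2\bigr)
 \le C_\rho\,\kappa^{2\alpha-1}\int_0^T\|v\|^2 .
\]
\end{lemma}

\begin{lemma}[Coercivity]\label{lem:coercive}
There are $c,C>0$ such that, at any time when $\|v\|_\infty\le c$,
\[
 \int A\ge(\tfrac12+c)\|v\|^2-C\|v_2\|^2-C\int_{|z|>1}|v|^2 .
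\]
\end{lemma}

All constants are independent of $\eps$ and $R$. The uniformity in $\eps$
matters in Lemma~\ref{lem:quiet}, because the growth rates of the layer are
unbounded as $\eps\to0$. Lemma~\ref{lem:coercive} is fully nonlinear: near the
singular line, $v$ need not be small compared with $U$.

\section{Concentration of a small error}\label{sec:conc}

\begin{proposition}[Concentration]\label{prop:conc}
For $\rho,\delta\in(0,1]$ there is $\sigma>0$ such that, if the solution is
$\sigma$-admissible, $T\le1$ and $M(T)\le\sigma$, then
\[
 \int_0^T\!\!\int_{|z|>\rho}\bigl(|v|^2+A\bigr)\le\delta M(T).
\]
\end{proposition}

\begin{proof}
Consider a sequence of such solutions and times with $\sigma\to0$, and put
$m=M(T)$. By Lemma~\ref{lem:weak}(b), $\nu(T)\to0$, so $\ell\to0$ uniformly.
Also $T\|v^0\|^2\le\sigma m$. Lemma~\ref{lem:weak}(a) gives
$\int_0^T\|v\|_{H^{-1}}^2\le CK^{-2}m+o(m)$ for each fixed $K$. Hence
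$\int_0^T\|v\|_{H^{-1}}^2=o(m)$.

Fix $\kappa>0$, and let $\chi(y)$ be a smooth cutoff equal to zero for
$|y|\le\kappa/4$ and to one for $|y|\ge\kappa/2$. Eventually
$|\varpi|=|\Omega(\eta)-\Omega(y)|\le C_\kappa|\ell|$ on its support. The
div--curl estimate and \eqref{eq:basic} give
$\int_0^T\|\chi v\|_{H^1}^2\le C_\kappa m$. By interpolation,
$\int_0^T\|\chi v\|^2=o(m)$. Trajectories ending in $\{|y|>\kappa\}$ stay in
$\{\chi=1\}$, so $\sup_t\int_{|y|>\kappa}\ell^2=o(m)$. With
\eqref{eq:Apoint}, this yields
\[
 \int_0^T\!\!\int_{|y|>\kappa}(|v|^2+A)=o(m).
\]
For small $\kappa$, the rest of $\{|z|>\rho\}$ eventually lies in
$\{|x|\ge\rho/2,\ |\eta|\le2\kappa\}$. By Lemma~\ref{lem:quiet} it contributes
at most $C_\rho\kappa^{2\alpha-1}m$. Now let $\kappa\to0$.
\end{proof}

By rescaling, this proposition and Lemma~\ref{lem:weak}(b) also hold for
$T\le T_*$, with $\sigma$ depending on $T_*$.

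\begin{proposition}[Upper bound]\label{prop:upper}
There are $T_0\in(0,1]$ and $\sigma_0>0$ such that every
$\sigma_0$-admissible solution satisfies $\|v(t)\|\le1$ for $t\le T_0$.
\end{proposition}

\begin{proof}
Suppose that $\|v\|\le1$ on $[0,T]$, with $T\le T_0$. Then $M(T)\le2T_0$. For
small $T_0$ and $\sigma_0$, Lemma~\ref{lem:weak}(b) gives
$\nu(T)\le\min\{1,\nu_1,\kappa_1/2\}$. We estimate $\Omega v_2$ in three
regions. On $\{|x|\ge1,\ |\eta|\le\kappa_1\}$ use Lemma~\ref{lem:quiet}. On
$\{|x|,|y|\le1\}$ use $\|v\|_\infty\le1$. Elsewhere $\Omega$ is bounded. Thus
$\int_0^T\|\Omega v_2\|^2\le CT$, and \eqref{eq:v} gives
$\|v(T)\|^2\le\sigma_0^2+CT_0\le1/2$. A continuity argument completes the
proof.
\end{proof}

\section{Growth forced by the concentrated error}\label{sec:growth}

In this section the solution is $\sigma$-admissible, with $\sigma$ small
enough for Proposition~\ref{prop:mode}.

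\subsection{The virial identity}

Let $k\in\mathcal K=[1,2]\cap R^{-1}\mathbb Z$. Take $\gamma$ and $\zeta$ from
Proposition~\ref{prop:mode}, let $\varphi$ and $\xi$ be the corresponding
adjoint solution, and put $\lambda=k\gamma$. Fix smooth even functions $\chi$
and $\beta_1$ with $\chi=1$ and $\beta_1=y^2/2$ on $[-1,1]$, and with
$\chi=\beta_1'=0$ outside $[-2,2]$. Define
\[
 b=e^{-\lambda t}\chi(y)\cos kx,\qquad
 \beta=\frac2\gamma\Psi-2k^2\zeta(0)\beta_1,\qquad
 \mathcal L_k(t)=\int v\cdot\xi-\int bA_\beta .
\]

\begin{lemma}\label{lem:virial}
One has $\mathcal L_k(0)=2I/\gamma+O(\sigma|I|)$ and
\begin{equation}\label{eq:virial}
 \mathcal L_k'=e^{-\lambda t}\bigl(2k\|v_2\|^2+\mathcal E\bigr),
\end{equation}
where, with $\iota=\min\{2\alpha-1,1-\alpha\}$,
\begin{equation}\label{eq:E}
 |\mathcal E|\le C\sigma|I|+C\int
 \Bigl(\min\{1,|z|+\sigma+\|\ell\|_\infty\}^{\iota}+\|v\|_\infty\Bigr)
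 \bigl(|v|^2+A\bigr).
\end{equation}
For each $t$ there is $k\in\mathcal K$ such that
\begin{equation}\label{eq:Lupper}
 |\mathcal L_k(t)|\le Ce^{-\gamma_-t}\bigl(\|v(t)\|+\|v(t)\|^2+|I|\bigr).
\end{equation}
\end{lemma}

\begin{proof}
We have $|\beta_1'|\le C\min\{1,\eps+|y|\}^{1-\alpha}|\Psi'|$. Also
$\mathsf y(\omega)=|\eta|$ on particles that start outside $B_\sigma$, and
$\mathsf y(\omega)\le C\sigma$ on the others. The definition of $A_\beta$
therefore gives
\begin{equation}\label{eq:Abeta1}
 |A_{\beta_1}|\le C\min\{1,|y|+\sigma+\|\ell\|_\infty\}^{1-\alpha}A .
\end{equation}
By \eqref{eq:expansion}, $\xi(0,z)=-(2U/\gamma)e_1+O(|z|)$. Together with
admissibility, this gives the value of $\mathcal L_k(0)$.

Equations \eqref{eq:duality} and \eqref{eq:Abeta} give the exact identity
\[
 \mathcal L_k'=\int\bigl(\varphi_{xy}+\tfrac12b_x\beta'\bigr)(v_1^2-v_2^2)
 +\int\bigl(\varphi_{yy}-\varphi_{xx}+(b\beta')_y\bigr)v_1v_2
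 +\int(\lambda b-u\cdot\nabla b)A_\beta .
\]
Remove the factor $e^{-\lambda t}$. By \eqref{eq:expansion}, the first
coefficient is $-k+O(\min\{1,|z|\}^\alpha)$. In the second,
$\beta''=2\Omega/\gamma-2k^2\zeta(0)$ for $|y|\le1$, which cancels both the
singular and the constant term of \eqref{eq:expansion}. What remains is
$O(\min\{1,|y|\}^{2\alpha-1})$. The third coefficient is
$\lambda+O(\min\{1,|z|\}+\|v\|_\infty)$, and
$\lambda A_\beta=2kA+O(|A_{\beta_1}|)$. Up to the errors in \eqref{eq:E}, the
sum is therefore
\[
 k\int\bigl(2A-v_1^2+v_2^2\bigr)=2k\|v_2\|^2+O(\sigma|I|),
\]
by \eqref{eq:basic}. This proves \eqref{eq:virial}.

The set $\mathcal K$ has at least $R-1$ elements. By Parseval's identity, one
of them satisfies $\|\int v(t)e^{\ii kx}\dd x\|_{L^2_y}\le C\|v(t)\|$. The
decay of $\zeta$, with \eqref{eq:Abeta1} and \eqref{eq:basic}, gives
\eqref{eq:Lupper}.
\end{proof}

\begin{proposition}\label{prop:source}
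For $T_*\ge1$ and $\delta>0$ there is $\sigma>0$ with the following property.
If the solution is $\sigma$-admissible, $T\le T_*$, $M(T)\le\sigma$ and
$k\in\mathcal K$, then
\begin{gather}
 \Bigl|\mathcal L_k(T)-\frac{2I}\gamma
 -2k\int_0^Te^{-\lambda t}\|v_2\|^2\dd t\Bigr|\le\delta\bigl(M(T)+|I|\bigr),
 \label{eq:source}\\
 \int_0^T\|v\|^2\le C\int_0^T\|v_2\|^2+\delta M(T).\label{eq:control}
\end{gather}
The constant $C$ depends only on $\alpha$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:weak}(b), $\|v\|_\infty$ and $\|\ell\|_\infty$ tend to zero
with $\sigma$. Integrate \eqref{eq:E} in time and split the space integral at
$|z|=\rho$. By \eqref{eq:basic}, the inner part is at most
$C(\rho^\iota+o(1))M(T)$. By Proposition~\ref{prop:conc}, the outer part is
$o(M(T))$. Choosing first $\rho$ and then $\sigma$ proves \eqref{eq:source}.
Lemma~\ref{lem:coercive} and \eqref{eq:basic} give
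\[
 c\|v\|^2\le C\|v_2\|^2+C\int_{|z|>1}|v|^2+\sigma|I| .
\]
Integration and Proposition~\ref{prop:conc} prove \eqref{eq:control}.
\end{proof}

\subsection{Exclusion of slow growth}

If $I<0$, the two main terms in \eqref{eq:source} could cancel. Condition
(ii) below makes one of them dominant.

\begin{proposition}\label{prop:noslow}
For each $n\ge1$ and all sufficiently small $\sigma$, no $\sigma$-admissible
solution has both of the following properties.
\begin{enumerate}
\item[(i)] For some $S\ge1/\sigma$ with $S^{2\mu}\le R$, one has
$M(1)\ge S^{-2n}$ and
\[
 M(t)\le\min\{M(1)\,t^{N+n},\ \sigma t^N\}\qquad(1\le t\le S).
\]
\item[(ii)] Either $|I|\le\sigma M(1)$, or $\|v(t)\|^2\le\sigma|I|$ for all
$t\le1/\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that such solutions exist along a sequence $\sigma\to0$, and put
$m=M(1)$. For $1\le t\le S$, the solution rescaled at time $t$ is
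$\sigma$-admissible and has $M(1)\le\sigma$. Lemma~\ref{lem:weak}(b) therefore
gives $\|v(t)\|_\infty\le t^{\alpha\mu}$ on $[1,S]$. By
Lemma~\ref{lem:virial} and \eqref{eq:basic},
\begin{equation}\label{eq:late}
 |\mathcal L_k'(t)|\le Ce^{-\gamma_-t}\,t^{\alpha\mu}M'(t)\qquad(1\le t\le S).
\end{equation}
Choose $t'\in[S/2,S]$ with $M'(t')\le2S^N$, and then choose $k$ by
\eqref{eq:Lupper}. Since $m\ge S^{-2n}$, we have
$|\mathcal L_k(t')|\le CS^Ne^{-\gamma_-S/2}=o(m)$.

Fix $T\ge1$. Integrate \eqref{eq:late} over $[T,t']$, using
$M(t)\le mt^{N+n}$, and apply \eqref{eq:source} on $[0,T]$. This gives
\[
 \limsup\frac1m\Bigl|\frac{2I}\gamma+2k\int_0^Te^{-\lambda t}\|v_2\|^2\dd t\Bigr|
 \le C_ne^{-\gamma_-T/2},
\]
where $T$ is arbitrary. Pass to a subsequence on which one alternative of (ii)
holds. In the first, $I=o(m)$, so $\int_0^1\|v_2\|^2=o(m)$. Then
\eqref{eq:control} gives $m=o(m)$. In the second, the integral is $o(m)$, so
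$I=o(m)$, whereas $m\le2|I|$. Both conclusions are impossible.
\end{proof}

\section{Completion of the proof}\label{sec:completion}

\subsection{The accumulated error}

Fix $n$ and a seed $V$. Fix $\sigma$, depending only on $\alpha$ and $n$,
small enough for Proposition~\ref{prop:noslow} and for the applications in
Section~\ref{subsec:each}. For the datum \eqref{eq:data},
\[
 |I|=c_Va\eps^{2+2\alpha},\qquad \|v^0\|^2=O(a)|I|,\qquad
 \int|z||v^0|=O(\eps^{1-\alpha})|I|,
\]
where $c_V>0$ by \eqref{eq:seed} and the constants depend on $V$. Moreover,
$0\le A\le|\varpi|\,|\Psi(y)-\Psi(\mathsf y(\omega))|$. Scaling and the
continuity of $\mathsf y$ give $\int A(0)=o(|I|)$ as $a\to0$, uniformly in
$\eps$. Rescaling preserves the form \eqref{eq:data} and changes only $\eps$
and $R$. Hence there are $C_1$ and $a_0$ such that, for $a\le a_0$, the
solution rescaled at time $\tau$ is $\sigma$-admissible whenever
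\[
 \tau_*:=C_1\eps^{1-\alpha}\le\tau\le\sigma .
\]

Let $t\le1$ satisfy the lower bound in \eqref{eq:range}. We claim that
\begin{equation}\label{eq:Mlower}
 M(t)\ge c_nt^N,\qquad c_n=(\sigma/2)^{2(N+n)} .
\end{equation}
Define the barrier
\[
 \mathsf b(\tau)=\tau^N(\tau/t)^n+\tfrac12|I|\tau\min\{\tau/\tau_*,\,2/\sigma\}.
\]
It satisfies $\mathsf b(s\tau)\le s^{N+n}\mathsf b(\tau)$ for $s\ge1$. Since
$\tau_*^{N-1}=C_1^{N-1}\eps^{2+2\alpha}$, a sufficiently large $C_V$ in
\eqref{eq:range} gives $\tau_*\le t$ and
$\mathsf b(\tau_*)\le|I|\tau_*\le M(\tau_*)$. Let $t_1$ be the last time in
$[\tau_*,t]$ at which $M\ge\mathsf b$, and put $S=(t/t_1)^{1/2}$. If
$S\le2/\sigma$, then $M(t)\ge\mathsf b(t_1)$ proves \eqref{eq:Mlower}.

Suppose that $S>2/\sigma$. Then $t_1\le S^{-2}$, $M(t_1)=\mathsf b(t_1)$, and
$M\le\mathsf b$ on $[t_1,t]$. Rescale at time $t_1$. The new solution is
$\sigma$-admissible, with $R\ge S^{2\mu}$. Its accumulated error $\widetilde M$
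satisfies $\widetilde M(1)\ge S^{-2n}$ and, for $1\le s\le S$,
\[
 \widetilde M(s)\le\widetilde M(1)s^{N+n},\qquad
 \widetilde M(s)\le s^N\bigl(S^{-n}+\sigma^{-1}|I|\tau_*^{1-N}\bigr)
 \le\sigma s^N,
\]
after decreasing $a_0$. This is property (i) of
Proposition~\ref{prop:noslow}.

If $t_1\ge2\tau_*/\sigma$, then $M(t_1)\ge|I|t_1/\sigma$, which is the first
alternative of (ii). Otherwise \eqref{eq:v} and $\Omega\le\eps^{\alpha-1}$
give, in the original variables,
\[
 \|v(\tau)\|^2\le e^{2C_1/\sigma^2}\|v^0\|^2\le\sigma|I|
 \qquad(\tau\le t_1/\sigma),
\]
after a last decrease of $a_0$. This is the second alternative. Either case
contradicts Proposition~\ref{prop:noslow}, and \eqref{eq:Mlower} follows.

\subsection{The error at each time}\label{subsec:each}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $T_1\le T_0$ be small, depending only on $\alpha$, and set
$t_0=\sigma T_1$. Given $t$ as in \eqref{eq:range}, rescale at time $t/T_1$.
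The new solution is $\sigma$-admissible, and $t$ has become $T_1$. In the new
variables, Proposition~\ref{prop:upper} and \eqref{eq:Mlower} give
\[
 \|v(T_1)\|\le1,\qquad c_nT_1^N\le M(T_1)\le2T_1 .
\]
The new moment satisfies $|I|\le c_VC_V^{1-N}$. By increasing $C_V$, we make it
as small a fraction of $M(T_1)$ as we wish.

For small $T_1$ and $\sigma$, Lemma~\ref{lem:weak}(b) gives
$\|v(T_1)\|_\infty\le1$, and Proposition~\ref{prop:conc} gives
\[
 \int_0^{T_1}\!\!\int_{|z|>1}|v|^2\le\frac{M(T_1)}{200}
 \le\frac1{100}\int_0^{T_1}\|v\|^2 .
\]
Apply Proposition~\ref{prop:source} with $T_*=1$ and a small
$\delta=\delta(\alpha)$. It yields $\mathcal L_k(T_1)\ge cM(T_1)-C|I|$ for
every $k\in\mathcal K$. For some $k$, \eqref{eq:Lupper} gives
$\mathcal L_k(T_1)\le C(\|v(T_1)\|+|I|)$. Therefore
$\|v(T_1)\|\ge c\,c_nT_1^N$. The unit of length is $T_1^{-\mu}r(t)$, so
undoing the rescaling proves \eqref{eq:law} and \eqref{eq:local}.
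\end{proof}

\subsection{The limiting evolutions}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $2<p<\mu$. The initial vorticities are bounded by $C|y|^{\alpha-1}$ and
converge to $U_0'$ in $L^p$. Hence $u^{\eps_j,a_j}$ is bounded in
$L^\infty_tW^{1,p}$, and its time derivative is bounded in $L^\infty_tL^2$.
This gives precompactness in the uniform norm. A limit point $u$ solves
\eqref{eq:euler}, starts from $U_0e_1$ and conserves energy. Its vorticity
belongs to $L^\infty_tL^p$ and solves the transport equation with drift
$u\in L^\infty_tW^{1,p}$. By the theorem of DiPerna and Lions \cite{DL},
applied on the reflected torus, such a solution is unique, belongs to
$C_tL^p$, and is transported by the regular Lagrangian flow.

Every $t\in(0,t_0]$ eventually satisfies \eqref{eq:range}, so \eqref{eq:law}
and \eqref{eq:local} pass to the limit. Suppose that $u$ equals a nontrivial
horizontal translate of itself. For small $t$, two disjoint disks would then
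each carry at least $99/100$ of the positive quantity $\int_0^t\|v\|^2$. This
is impossible.
\end{proof}

\section{Proofs of the three estimates}\label{sec:proofs}

\subsection{Weak and uniform bounds}

\begin{proof}[Proof of Lemma~\ref{lem:weak}]
(a) The norm $\|\Pi_Kv(t)\|_{H^{-1}}$ is attained on a field $\xi(t)$ of unit
$H^1$ norm which is divergence-free, tangent to the walls and fixed by
$\Pi_K$. Solve \eqref{eq:adjoint} backward from it. Since $\Omega$ is bounded
in $L^2(\R)+L^\infty(\R)$, we have $\|\Omega\xi_1\|\le C\|\xi\|_{H^1}$ and
$\|\Omega\partial_x\xi_1\|\le CK\|\xi\|_{H^1}$. Also
$\|\nabla\xi\|=\|\curl\xi\|$. The energy estimates for the two equations in
\eqref{eq:adjoint} give $\|\xi\|_{H^1}\le e^{CKt}$ on $[0,t]$. Now integrate
\eqref{eq:duality}.

(b) Let $\sigma\to0$, and work on an initial interval where
$\|v\|_\infty\le1$. There the particles with $|\eta|\le1$ travel a bounded
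distance. Measure preservation and $\omega\le C|\eta|^{\alpha-1}$ show that
$\varpi$ is bounded in $L^{q_1}_{\rm ul}$ for $q<q_1<\mu$. Given $\kappa>0$,
we have $|\varpi|\le C_\kappa|\ell|$ outside the union of $\{|y|<\kappa\}$,
$\{|\ell|>\kappa/2\}$ and the image of $B_\sigma$. Since
$\|\ell\|^2\le\sigma$, it follows that $\varpi\to0$ in measure, uniformly over
unit disks. Thus $\|\varpi\|_{L^q_{\rm ul}}\to0$.

Let $S_0$ be a smooth Fourier cutoff, equal to one near zero and supported in
the unit disk. The field $v-S_0v$ is the convolution of $\varpi$ with a kernel
bounded by $C|z|^{-1}(1+|z|)^{-3}$. Since $q>2$,
\[
 \|v\|_\infty\le C\|\Pi_1v\|_{H^{-1}}+C\|\varpi\|_{L^q_{\rm ul}} .
\]
The right side tends to zero by (a). This holds at $t=0$ and propagates the
condition $\|v\|_\infty\le1$ to $[0,T]$. Finally, local elliptic regularity
gives $\|\nabla v\|_{L^q_{\rm ul}}\le C(\|v\|_\infty+\|\varpi\|_{L^q_{\rm ul}})$.
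\end{proof}

\subsection{The layer away from the seed}

\begin{proof}[Proof of Lemma~\ref{lem:quiet}]
Constants in this proof may depend on $\rho$. Write $\nu=\nu(T)$ and
$\partial=\partial_x$.

\subsubsection*{Level-set coordinates}
Choose $h$ with $2h^\alpha=\rho/8$. For $|x_0|\ge\rho$ put
\[
 d(t,x,\eta)=\min\{h-|\eta|,\ \rho/2-|x-x_0|-2h^\alpha t\}-ht/4,\qquad
 \mathcal O=\{d>0,\ 0\le t\le T\}.
\]
Then $d\le1$ and $|\nabla d|\le1$, where $\nabla=(\partial_x,\partial_\eta)$.
For small $\nu$, particles with $|\eta|\le h$ have $|u_1|\le2h^\alpha$. Hence
\begin{equation}\label{eq:outflow}
 (\partial_t+u_1\partial)d\le-h/4 .
\end{equation}
So $\mathcal O$ is invariant backward along trajectories. These trajectories
start in $\{|x|>\rho/2\}$, and therefore $\omega=\Omega(\eta)$ on them.

Suppose provisionally that $\partial_y\eta\ge1/2$ on these trajectories. For
$(t,x,\eta)\in\mathcal O$, the function $\eta(t,x,\cdot)$ can cross the value
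$\eta$ only upward. It therefore attains that value at exactly one height
$Y(t,x,\eta)$. From now on $u$ is evaluated at $(t,x,Y)$. Put
\[
 p=(Y_x,\ Y_\eta-1),\qquad g=u_1-U(\eta)-\ii u_2 .
\]
The equation $Y_t+u_1Y_x=u_2$ and incompressibility give
$\partial_tY_\eta+\partial(u_1Y_\eta)=0$. Together with the identity
$(\partial_x+\ii\partial_y)(u_1-\ii u_2)=\ii\omega$ in the original
coordinates, they yield
\begin{align}
 \partial_tp+\partial(u_1p)&=-\partial(\Im g,\Re g),\qquad p(0)=0,
 \label{eq:T}\\
 (\partial_\eta-\ii\partial)g
 &=\Omega(\eta)(p_2-\ii p_1)+\ii(p_2\,\partial g-p_1\partial_\eta g).
 \label{eq:El}
\end{align}
Since $\partial u_1=\Re\partial g$, the function
$F_n=(\partial_t+u_1\partial)\partial^np$ satisfies
\begin{equation}\label{eq:Fn}
 |F_n|\le|\partial^{n+1}g|
 +\sum_{j=1}^{n+1}\binom{n+1}j|\partial^jg||\partial^{n+1-j}p| .
\end{equation}

\subsubsection*{Finiteness of the norms}
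We need the qualitative fact that the flow $X(t,\cdot)$ is analytic on compact
subsets of $\D_R\setminus\supp v^0$, uniformly for $t\le T$. This goes back to
Alinhac and M\'etivier \cite{AM}. We include a proof by the parameter trick of
\cite{Angenent}.

Let $\chi$ be a cutoff supported in that set, and let
$\Phi_\varsigma(z)=z+\varsigma\chi(z)$ for small $\varsigma\in\R^2$. In complex
notation, $Z=X\circ\Phi_\varsigma$ solves $\partial_tZ=w$, where
\[
 \partial_1Z\,\partial_2\overline w-\partial_2Z\,\partial_1\overline w
 =(\omega(0)\circ\Phi_\varsigma)\det\nabla\Phi_\varsigma ,
\]
$w_2=0$ on the walls, and the circulation $\int w_1\partial_1Z_1$ on one wall
is a given constant. This linear problem for $w$ depends linearly on $Z$. When
$Z$ is a $C^{1,1/2}$ diffeomorphism preserving each wall, it is the div--curl
problem in new coordinates. It then defines an isomorphism from tangent
$C^{1,1/2}$ fields onto $\{f\in C^{1/2}:\int\Im f=0\}\times\R$. The right side
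is analytic in $\varsigma$ with values in $C^{1/2}$. Thus $Z$ solves an analytic
ordinary differential equation in a Banach space, and it depends analytically
on $\varsigma$. Where $\chi=1$ we have $Z(t,z)=X(t,z+\varsigma)$, which proves
the fact.

By the implicit function theorem, $p$ and $g$ are analytic in $(x,\eta)$,
uniformly on $\mathcal O$. Their radius of analyticity may depend on $\eps$.
We use this only to know that the Gevrey norms below are finite and continuous
in time.

\subsubsection*{A uniform Gevrey bound}
Put $\vartheta=1-2/q$. Fix $1<s<2$ with $b:=s(1-\vartheta)<1$, and let
$W_n=L_0^n\,n!^s$, where $L_0\ge1$ is chosen below. Since $s>1$, the sums
$\sum_j\binom nj^{1-s}$ are bounded. Consequently
\begin{equation}\label{eq:sums}
 \sum_{j=0}^n\binom njW_jW_{n-j}\le CW_n,\qquad
 \sum_{j=1}^{n+1}\binom{n+1}j\,jW_{j-1}W_{n+1-j}\le C(n+1)W_n .
\end{equation}
With norms taken on the time slice of $\mathcal O$, define
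\[
 \mathcal P(t)=\sup_nW_n^{-1}\|d^n\partial^np\|_\infty,\qquad
 \mathcal G(t)=\sup_nW_n^{-1}\|d^n\partial^n\nabla g\|_q .
\]
We work as long as $\mathcal P\le c_0$, for a small constant $c_0$.

From $g=v_1-\ii v_2+U(Y)-U(\eta)$ and $\Omega(\eta)-\Omega(Y)=\varpi$, we get
$\|\nabla g\|_q\le C(\nu+\mathcal P)$. For $n\ge1$, apply the
Calder\'on--Zygmund inequality
$\|\nabla f\|_q\le C\|(\partial_\eta-\ii\partial)f\|_q$ to the compactly
supported function $f=d_+^n\partial^ng$. By \eqref{eq:El} and \eqref{eq:sums},
\[
 \|d^n\partial^n\nabla g\|_q
 \le C\bigl(nW_{n-1}\mathcal G+W_n\mathcal P+W_n\mathcal P\mathcal G\bigr),
\]
with $C$ independent of $L_0$. Since $nW_{n-1}\le W_n/L_0$, a large $L_0$ and a
small $c_0$ give
\begin{equation}\label{eq:G}
 \mathcal G\le C(\nu+\mathcal P).
\end{equation}

For $j\ge1$, use Morrey's inequality on the disk of radius
$dW_{j-1}/(2W_j)\le d/(2j)$, on which $d^j$ varies by a bounded factor. It
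gives $|\partial^jg|\le Cd^{\vartheta-j}j^bW_{j-1}\mathcal G$. By
\eqref{eq:Fn} and \eqref{eq:sums},
\[
 |F_n|\le Cd^{\vartheta-1-n}W_n\mathcal G\bigl((n+1)^b+(n+1)\mathcal P\bigr).
\]
Follow the trajectory backward from a point of $\mathcal O$ at time $t$. By
\eqref{eq:outflow}, its weight $d_\tau$ at time $t-\tau$ is at least
$d+h\tau/4$. Hence $(d/d_\tau)^n\le e^{-nh\tau/(4d_\tau)}$. Using
$b\ge1-\vartheta$ and $d_\tau\le1$, we obtain
\[
 (n+1)^b(d/d_\tau)^nd_\tau^{\vartheta-1}\le C\tau^{-b},\qquad
 \int_0^t(n+1)(d/d_\tau)^nd_\tau^{\vartheta-1}\dd\tau\le C .
\]
Integrate $F_n$ along the trajectory and use \eqref{eq:G}. With
$\overline{\mathcal P}(t)=\sup_{[0,t]}\mathcal P$, the result is
\[
 \overline{\mathcal P}(t)
 \le C\int_0^t\tau^{-b}\bigl(\nu+\overline{\mathcal P}(t-\tau)\bigr)\dd\tau
 +C(\nu+c_0)\overline{\mathcal P}(t).
\]
The last term is absorbed. Since $b<1$, the singular Gr\"onwall inequality
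gives $\mathcal P+\mathcal G\le C\nu$. For small $\nu_\rho$ this improves both
provisional conditions, so the bound holds on $[0,T]$. In particular
$d|\partial u_1|\le C\nu$.

\subsubsection*{A linear bound in $L^2$}
For $\Lambda\ge1$, let $|\cdot|_\eta$ be the $L^2$ norm on the slice of
$\mathcal O$ at height $\eta$, for the measure
$e^{-2\Lambda t}\dd x\dd t$. Let $|f|_*^2=\int|f|_\eta^2\dd\eta$, and set
\[
 \mathcal P_2=\sup_{n,\eta}W_n^{-1}|d^{n+1}\partial^np|_\eta,\qquad
 \mathcal G_2=\sup_nW_n^{-1}|d^{n+1}\partial^n\nabla g|_* .
\]
For any complex function $f$, the difference
$|\nabla f|^2-|(\partial_\eta-\ii\partial)f|^2$ is twice the Jacobian of
$(\Re f,\Im f)$. Integrating it by parts gives, for compactly supported
Lipschitz $\chi$,
\[
 \|\chi\nabla f\|\le C\|\chi(\partial_\eta-\ii\partial)f\|
 +C\|\nabla\chi\,\Im f\| .
\]
Apply this with $\chi=d_+^{n+1}$ and $f=\partial^ng$. For $n=0$ the last term
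involves only $\Im g=-v_2$. For $n\ge1$ it contributes at most
$CW_n\mathcal G_2/L_0$, which is absorbed if $L_0$ was chosen large. The
quadratic terms of \eqref{eq:El} contribute $C\nu W_n\mathcal G_2$. Since
$\Omega\in L^2(-h,h)$, we conclude that
\begin{equation}\label{eq:G2}
 \mathcal G_2\le C\bigl(|v_2|_*+\mathcal P_2\bigr).
\end{equation}

For $j\ge1$, integration of $\partial_\eta(d_+^{2j+1}|\partial^jg|^2)$ gives
$|d^{j+1/2}\partial^jg|_\eta\le Cj^{s/2}W_{j-1}\mathcal G_2$. By
\eqref{eq:Fn} and \eqref{eq:sums},
\[
 |d^{n+3/2}F_n|_\eta\le CW_n\mathcal G_2\bigl((n+1)^{s/2}+(n+1)\nu\bigr).
\]
Differentiate $e^{-2\Lambda t}\int d_+^{2n+2}|\partial^np|^2\dd x$ in time and
integrate over $[0,T]$. By \eqref{eq:outflow} and $d|\partial u_1|\le h/4$,
\[
 2\Lambda|d^{n+1}\partial^np|_\eta^2+\frac h4(n+1)|d^{n+1/2}\partial^np|_\eta^2
 \le2|d^{n+1/2}\partial^np|_\eta\,|d^{n+3/2}F_n|_\eta .
\]
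Young's inequality and $d\le1$ now give
\[
 \mathcal P_2^2\le C\Bigl(\sup_n\frac{(n+1)^{s-1}}{\Lambda+n+1}+\nu^2\Bigr)
 \mathcal G_2^2 .
\]
Since $s<2$, the coefficient is small for a fixed large $\Lambda$ and small
$\nu_\rho$. Then \eqref{eq:G2} yields
\begin{equation}\label{eq:H1}
 \int_{\mathcal O}d^2|\nabla g|^2\le Cm_0,\qquad
 m_0:=\int_0^T\!\!\int_{|x-x_0|<\rho/2}|v|^2 .
\end{equation}

\subsubsection*{Return to the Eulerian quantities}
Restrict to $\mathcal O'=\{d>h/4\}$, whose time slices are rectangles of height
at least $h$. By \eqref{eq:H1} and the one-dimensional Sobolev inequality,
$\iint\sup_\eta v_2^2\dd x\dd t\le Cm_0$. The set $\mathcal O'$ is backward
invariant, $\partial u_1$ is bounded on it, and
$(\partial_t+u_1\partial)\ell=v_2$. The energy estimate gives
$\sup_\eta\iint\ell^2\dd x\dd t\le Cm_0$. By \eqref{eq:Apoint},
\[
 \int_{\mathcal O'\cap\{|\eta|\le\kappa\}}\bigl(A+|U(Y)-U(\eta)|^2\bigr)
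 \le C\kappa^{2\alpha-1}m_0\qquad(0<\kappa\le h).
\]
In particular $\int_{\mathcal O'}|g|^2\le Cm_0$, and \eqref{eq:H1} gives
$\iint\sup_\eta|g|^2\dd x\dd t\le Cm_0$. We also have
$|v|\le|g|+|U(Y)-U(\eta)|$ and
$\int_{-\kappa}^\kappa\Omega(Y)^2\dd\eta\le C\kappa^{2\alpha-1}$. Hence the
integral of $|v|^2+A+\Omega^2v_2^2$ over
$\mathcal O'\cap\{|\eta|\le\kappa\}$ is at most $C\kappa^{2\alpha-1}m_0$.

The set $\mathcal O'$ contains $\{|x-x_0|\le\rho/8,\ |\eta|\le h/4\}$. Summing
over a family of points $x_0$ with bounded overlap proves the lemma, with
$\kappa_\rho=h/4$.
\end{proof}

\subsection{Coercivity of Arnold's invariant}

Define $\Phi$ on $[0,\infty)$ by $\Phi(\Psi)=U^2/2$. Then
$\Phi'(\Psi)=\Omega$, so $\Phi$ is concave. The function
$G(\omega)=\max_{\Theta\ge0}(\Phi(\Theta)-\omega\Theta)$ has derivative
$-\Psi(\mathsf y(\omega))$. Hence $A=\Psi\varpi+G(\omega)-G(\Omega)$. Taking
$\Theta=\Psi+\theta$ in the maximum gives
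\begin{equation}\label{eq:young}
 A\ge-\theta\varpi-\mathcal R(\theta)\quad\text{if }\Psi+\theta\ge0,\qquad
 \mathcal R(\theta):=\Phi(\Psi)+\Omega\theta-\Phi(\Psi+\theta).
\end{equation}
We will take for $\theta$ a corrected stream function. The next lemma bounds
$\mathcal R$ on each vertical line, and the two lemmas after it construct the
correction.

Let $\hh$ be the inverse of $\Psi|_{[0,\infty)}$, and put
$\cc(t)=t^2/\hh(t)$, with $\cc(0)=0$. For $0\le\delta\le1$ and $y\ge0$ we have
$U(\delta y)\le\delta^\alpha U(y)$. It follows that
\begin{equation}\label{eq:h}
 \frac{\delta t}{\hh(\delta t)}\le\delta^{\alpha/(1+\alpha)}\frac t{\hh(t)},
 \qquad \delta^2\cc(t)\le\cc(\delta t)\le\delta\cc(t),\qquad
 U(\hh(t))\le\frac{2t}{\hh(t)} .
\end{equation}

\begin{lemma}[One-dimensional coercivity]\label{lem:1d}
There is $c_1\in(0,1/2)$ with the following property. Let $\theta\in H^1(\R)$
have compact support, and suppose that $\Theta=\Psi+\theta$ has minimum
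$\Theta_*\ge0$. Then
\[
 \int\mathcal R(\theta)\dd y\le(\tfrac12-c_1)\int\theta'^2\dd y+C\cc(\Theta_*).
\]
\end{lemma}

\begin{proof}
By approximation we may assume that $\Theta_*=\Theta(y_*)>0$. Put
\[
 Z=\sgn(y-y_*)\hh(\Theta),\qquad Z_*=\hh(\Theta_*),\qquad
 f=\Theta'-U(Z)=U(Z)(Z'-1).
\]
We have $\int\Omega\theta=-\int U\theta'$. Away from $y_*$, the product
$U(Z)\Theta'$ is the derivative of $\int_0^ZU^2$. Completing the square gives
\begin{equation}\label{eq:square}
 \int\bigl(\tfrac12\theta'^2-\mathcal R(\theta)\bigr)
 =\int\bigl(\tfrac12f^2+U(Z)\Theta'-U(y)^2\bigr)
 =\frac12\int f^2-2\int_0^{Z_*}U^2 .
\end{equation}
The last term is at most $C\cc(\Theta_*)$ in size. It remains to prove that
$\int\theta'^2\le C\int f^2+C\cc(\Theta_*)$.

Write $l=Z-y$, $w^2=\eps^2+Z^2+l^2$ and $\varrho=|l|w^{\alpha-1}$. By
\eqref{eq:Udiff}, $|\theta'|\le|f|+C\varrho$. Regard
\[
 F(y,Z)=l^2Zw^{2\alpha-2}-\int_0^ls^2(\eps^2+s^2)^{\alpha-1}\dd s
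\]
as a function of two independent variables. Differentiation at fixed $l$ gives
$F_y+F_Z\ge(2\alpha-1)\varrho^2$. With $w_0^2=\eps^2+l^2$, we also have
\[
 F_Z=l^2\bigl(w^{2\alpha-2}-w_0^{2\alpha-2}\bigr)+O\bigl(|lZ|w^{2\alpha-2}\bigr).
\]
The first term obeys the same bound as the second. For $|Z|\le w_0$ this
follows from the mean value theorem. For $|Z|>w_0$ it follows from
$|l|w_0^{2\alpha-2}\le|Z|^{2\alpha-1}$. Hence $|F_Z|\le C|U(Z)|\varrho$.

The function $F(y,Z(y))$ vanishes for large $|y|$. Since
$\varrho\le U(|l|)$, its jump at $y_*$ is at most
$C\Theta_*(U(|y_*|)+U(Z_*))$. Integrating its derivative, we obtain
\[
 (2\alpha-1)\int\varrho^2\le C\int\varrho|f|+C\Theta_*U(|y_*|)+C\cc(\Theta_*).
\]
Now $\theta(0)-\theta(y_*)\ge\Psi(y_*)$, so $\cc(\Psi(y_*))\le\int\theta'^2$.
Consider separately the cases $\Theta_*\le\delta\Psi(y_*)$ and
$\Theta_*>\delta\Psi(y_*)$. By \eqref{eq:h}, for $0<\delta<1$,
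\[
 \Theta_*U(|y_*|)\le2\delta\int\theta'^2+2\delta^{-1}\cc(\Theta_*).
\]
A small $\delta$ completes the proof.
\end{proof}

\begin{lemma}[An envelope at one scale]\label{lem:onescale}
Let $g\ge0$ be Lipschitz with compact support in $\R^2$, and let $L>0$. There
is a continuous $\widehat g\in H^1$, supported within distance $CL$ of
$\supp g$, such that $\widehat g\ge g$ and
\begin{gather*}
 \|\nabla\widehat g\|^2
 \le C\bigl(\|g_x\|+L^{-1}\|g\|\bigr)\bigl(\|\nabla g\|+L^{-1}\|g\|\bigr),\\
 \int_{\{x:\,g(x,\cdot)\equiv0\}}\sup_y\widehat g^{\,2}\dd x
 \le CL\|g_x\|\|\nabla g\| .
\end{gather*}
\end{lemma}

\begin{proof}
Tile the plane by squares $Q$ of side $r$, with a standard smooth partition of
unity $\chi_Q$ subordinate to the squares $3Q$. For a function $F$ put
\[
 \mathcal M_rF=\sum_Q\|F\|_{L^\infty(3Q)}\chi_Q,\qquad
 [F]_r^2=\sum_Q\|F\|_{L^\infty(3Q)}^2,\qquad
 F_r^*(x)=\sup_{|x'-x|\le3r,\ y}|F(x',y)| .
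\]
Then $|F|\le\mathcal M_rF\le F_r^*$ and
$\|F_r^*\|_{L^2(\R)}\le Cr^{1/2}[F]_r$. Moreover,
$\|\nabla^i\mathcal M_rF\|\le Cr^{1-i}[F]_r$ for $i=0,1,2$. The
one-dimensional Sobolev inequality, used in $x$ and then in $y$, gives
\begin{equation}\label{eq:aniso}
 [F]_r^2\le C\sum_{i=0}^1r^{2i}\bigl(r^{-2}\|\partial_x^iF\|^2
 +r^{-1}\|\partial_x^iF\|\|\partial_x^iF_y\|\bigr).
\end{equation}

Let $r_j=2^{-j}L$, and let $J_r$ denote mollification in $x$ at scale $r$ by a
fixed even, compactly supported kernel. Put $g_0=J_Lg$ and
$g_j=(J_{r_j}-J_{r_{j-1}})g$ for $j\ge1$. By Plancherel's theorem, for
$i=0,1$,
\[
 \sum_{j\ge1}r_j^{2i-2}\|\partial_x^ig_j\|^2\le C\|g_x\|^2,\qquad
 \sum_{j\ge1}r_j^{2i}\|\partial_x^i\partial_yg_j\|^2\le C\|g_y\|^2 .
\]
Therefore \eqref{eq:aniso} yields
\[
 [L\partial_xg_0]_L^2+\sum_{j\ge1}[g_j]_{r_j}^2\le C\|g_x\|\|\nabla g\|,\qquad
 [g_0]_L^2\le CL^{-1}\|g\|\bigl(L^{-1}\|g\|+\|g_y\|\bigr).
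\]

Define $\widehat g=\sum_{j\ge0}\mathcal M_{r_j}g_j$. The series converges
uniformly and dominates $g$. After one integration by parts, the inner product
of the gradients of its $j$th and $j'$th terms is at most
$C2^{-|j-j'|}[g_j]_{r_j}[g_{j'}]_{r_{j'}}$. This proves the first bound. If
$g(x,\cdot)\equiv0$, then $g_0(x,\cdot)=-\sum_{j\ge1}g_j(x,\cdot)$, and so
\[
 \sup_y\widehat g(x,y)\le3(L\partial_xg_0)_L^*(x)+2\sum_{j\ge1}(g_j)_{r_j}^*(x).
\]
The second bound follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}[Lifting above the obstacle]\label{lem:lift}
For $0<\delta\le1/3$ there is $C_\delta$ with the following property. Let
$\phi\in C_c^\infty(B_3)$ satisfy $\phi(x,0)=0$ and
$\|\phi\|_\infty\le1/C_\delta$. Then there is a continuous $H\in H_0^1(B_4)$
such that $\Theta_*(x):=\min_y(\Psi+\phi+H)\ge0$ and
\[
 \|\nabla H\|^2+\int\cc(\Theta_*)\dd x
 \le C\delta\|\nabla\phi\|^2+C_\delta\|\phi_x\|^2 .
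\]
\end{lemma}

\begin{proof}
Let $f=\max\{0,-\Psi-\phi\}$ and $\overline f(x)=\max_yf(x,y)$. Where $f>0$ we
have $|U|\le2|\phi/y|$. Hardy's inequality gives
$\|\nabla f\|\le C\|\nabla\phi\|$, and clearly $\|f_x\|\le\|\phi_x\|$.

For fixed $x$, define $Y\ge0$ by $\cc(\Psi(Y))=\int\phi_y^2\dd y$. Since
$\phi^2\le|y|\int\phi_y^2\dd y$, the function $f(x,\cdot)$ vanishes for
$|y|\ge Y$ and is at most $\Psi(Y)$. Consequently
\begin{equation}\label{eq:fbounds}
 \int\cc(\overline f)\dd x\le\|\phi_y\|^2,\qquad
 \iint_{f>0}\frac{f^2}{\hh(f)^2}\le2\|\phi_y\|^2 .
\end{equation}

For $i\in\mathbb Z$ and a constant $K\ge1$, put
\[
 t_i=(1+\delta)^i,\qquad L_i=K\hh(t_i),\qquad
 g^i=\min\Bigl\{1,\frac{(f-t_{i-1})_+}{t_i-t_{i-1}}\Bigr\}.
\]
The gradients of the $g^i$ live on disjoint sets. With \eqref{eq:h} and
\eqref{eq:fbounds}, this gives
\[
 \sum_it_i^2\|g_x^i\|^2\le\frac C{\delta^2}\|\phi_x\|^2,\quad
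 \sum_it_i^2\|\nabla g^i\|^2\le\frac C{\delta^2}\|\nabla\phi\|^2,\quad
 \sum_i\frac{t_i^2}{L_i^2}\|g^i\|^2\le\frac C{\delta K^2}\|\nabla\phi\|^2 .
\]
Apply Lemma~\ref{lem:onescale} to $g^i$ at scale $L_i$, and define
\[
 H=\sup_it_{i+1}\min\{1,(2\widehat g^{\,i}-1)_+\}.
\]
If $t_i\le f<t_{i+1}$ at a point, then $g^i=1$ there. Hence $H\ge f$. Also
\[
 \|\nabla H\|^2\le4\sum_it_{i+1}^2\|\nabla\widehat g^{\,i}\|^2
 \le C\delta^{-2}\bigl(\|\phi_x\|+K^{-1}\|\nabla\phi\|\bigr)\|\nabla\phi\| .
\]
The choice $K=\delta^{-3}$ gives the required bound on $\nabla H$. Only levels
with $t_{i-1}<\|\phi\|_\infty$ occur, so $H$ is supported in $B_4$ when
$\|\phi\|_\infty$ is small.

Since $\min_y(\Psi+\phi)=-\overline f$, we have
$\Theta_*\le\sup_yH-\overline f$. Levels with $t_{i-1}<\overline f(x)$
contribute at most $(1+3\delta)\overline f(x)$ to $H(x,\cdot)$. Any other level
contributes only when $x$ belongs to
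\[
 E_i=\{x:\ g^i(x,\cdot)\equiv0,\ \sup_y\widehat g^{\,i}(x,y)>1/2\},
\]
and $|E_i|\le CL_i\|g_x^i\|\|\nabla g^i\|$. Using
$\cc(t_{i+1})L_i\le CKt_i^2$, we conclude that
\[
 \int\cc(\Theta_*)\dd x
 \le3\delta\int\cc(\overline f)\dd x+\sum_i\cc(t_{i+1})|E_i|
 \le3\delta\|\phi_y\|^2+CK\delta^{-2}\|\phi_x\|\|\nabla\phi\| .
\]
Young's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coercive}]
Put $\mathsf E=\|v\|$ and $\mathsf D=\|v_2\|+\|v\|_{L^2(|z|>1)}$, so that
$\mathsf D\le2\mathsf E$. Write $v=(\psi_y,-\psi_x)$, where $\psi$ has mean
zero on $B_2\setminus B_1$. Then $\varpi=\Delta\psi$. Let $\psi^\sharp$ be the
product of $\psi$ with a cutoff equal to one on $B_1$ and supported in $B_2$.
Poincar\'e's inequality, on the annulus and then in $x$, gives
\[
 \|\nabla\psi^\sharp-\nabla\psi\|+\|\psi^\sharp_x\|+\|\psi^\sharp\|\le C\mathsf D .
\]
Let $f(k,y)$ be the Fourier transform of $\psi^\sharp$ in $x\in\R$. Since
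$|f(k,0)|^2\le\|f(k,\cdot)\|_{L^2_y}\|f_y(k,\cdot)\|_{L^2_y}$, we have
$\|\psi^\sharp(\cdot,0)\|_{H^{1/2}}^2\le C\mathsf D\mathsf E$. Extend this
trace by the multiplier $e^{-(1+k^2)y^2}$, multiply by a cutoff equal to one
on $B_2$ and supported in $B_3$, and subtract the result from $\psi^\sharp$.
We obtain $\phi\in C_c^\infty(B_3)$ with
\[
 \phi(x,0)=0,\qquad\|\phi\|_\infty\le C\|v\|_\infty,\qquad
 \|\nabla\phi-\nabla\psi\|^2+\|\phi_x\|^2\le C\mathsf D\mathsf E .
\]

Let $\theta=\phi+H$, with $H$ from Lemma~\ref{lem:lift}. Then
$\Psi+\theta\ge0$ and
\[
 \|\nabla\theta-\nabla\psi\|^2+\int\cc(\Theta_*)\dd x
 \le C\delta\mathsf E^2+C_\delta'\mathsf D^2 .
\]
Integrate \eqref{eq:young}, and apply Lemma~\ref{lem:1d} on almost every
vertical line:
\[
 \int A\ge\int\nabla\psi\cdot\nabla\theta-(\tfrac12-c_1)\|\nabla\theta\|^2
 -C\int\cc(\Theta_*)\dd x
 \ge\bigl(\tfrac12+c_1-C\sqrt\delta\bigr)\mathsf E^2-C_\delta''\mathsf D^2 .
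\]
A fixed small $\delta$ proves the lemma.
\end{proof}

\end{document}
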